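# The triangular skyrmion lattice is the ground state of a chiral magnet near the critical field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, just below the critical field, the standard planar chiral magnet has a unique periodic ground state up to rigid motions, and that this state is a perfect triangular lattice of skyrmions. No restriction is placed on the period cell, degree or shape of the competitors. We prove the same for the ultrathin film model at every small prescribed density of topological charge. Finally, we show that the higher degree minimizers of Muratov, Simon and Slastikov split, for strong anisotropy, into degree-one skyrmions whose positions solve the disc packing problem in the domain.

## 1. Introduction

For $m=(m',m_3):\mathbb R^2\to\mathbb S^2$ and $\kappa>0$ let
$$e_\kappa(m)=|\nabla m|^2-2\kappa\, m'\cdot\nabla m_3+V(m),\qquad J(m)=m\cdot(\partial_1m\times\partial_2m).$$
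We consider two potentials:
$$\text{(Z)}\quad V=2(1+m_3),\qquad\qquad \text{(A)}\quad V=1-m_3^2 .$$
Model (Z) is the standard chiral magnet in a perpendicular field, of strength $4/\kappa^2$ in the units of [2]. Model (A) is the easy-axis film model of [14], rescaled. A rotation of $m'$ by $90^\circ$ gives the corresponding models with bulk Dzyaloshinskii–Moriya interaction.

A *periodic map* is an $H^1_{\rm loc}$ map that is periodic under some lattice $\Gamma$, of any size and shape. With $T=\mathbb R^2/\Gamma$, its energy and degree are $E_\kappa=\int_Te_\kappa$ and $N=\frac1{4\pi}\int_TJ$. A bar denotes division by $|T|$. We also write $E_\kappa$ and $N$ for the integrals over the plane when $m+e_3\in H^1(\mathbb R^2)$. The class $\mathcal A_d(\Omega)$ consists of such maps that have degree $d$ and equal $-e_3$ outside $\Omega$. Rigid motions act on the plane and rotate $m'$ accordingly.

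### Previous results

Skyrmion lattices were predicted in [1]. Bogdanov and Hubert [2] found numerically, in a circular cell approximation, that in model (Z) a lattice replaces the uniform state at a field close to $0.80$, where its period diverges. Triangular lattices were later observed [13]. The recent study [16] of the phase diagram asks for a rigorous understanding of these ground states.

The best rigorous results known to us are the following.

* Melcher [12] proved that $E_\kappa\ge0$ in (Z) for $\kappa\le2$, and that degree-one minimizers exist for $\kappa<2$.
* The degree-one minimizer was recently shown to be radial and unique up to translation, by a calibration. Di Fratta, Muratov, Simon and Slastikov [3] treat (A) for $\kappa<4/\pi$. Duan [4] treats (Z) for $\kappa\le\kappa_{\rm cal}$, where $2<\kappa_{\rm cal}<8/\pi$; that this range contains the transition was known only numerically. Li [10] treats mixed potentials.
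* For the explicitly solvable quartic potential, Ibrahim, Miura, Román and Shimizu [9] computed the minimal energy in every degree.
* Li and Melcher [11] constructed lattice solutions by bifurcation in a Ginzburg–Landau model without the constraint $|m|=1$.
* Muratov, Simon and Slastikov [14] proved that minimizers in $\mathcal A_d(\Omega)$ exist and concentrate at points for strong anisotropy. They ask whether skyrmions repel or coalesce, where they settle, and whether many skyrmions fill the domain or line its boundary.

For point particles, triangular crystallization is known for certain pair potentials by Theil [17], and for completely monotone ones by the recent preprint [15]. These results do not apply to a nonlinear field, which need not consist of particles and whose effective interaction is not a sum over pairs.

### New results

Let $\Lambda_\ell$ be the triangular lattice with spacing $\ell$. A *triangular skyrmion crystal* is a smooth critical point of the energy that is $\Lambda_\ell$-periodic, has degree one per cell, and is invariant under rotation by $\pi/3$.

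**Theorem 1.** *In model (Z), the minimal degree-one energy on the plane vanishes at exactly one $\kappa_c\in(0,9/4)$.*

1. *If $\kappa\le\kappa_c$, every periodic map has $\bar E_\kappa(m)\ge0$, with equality only for $m\equiv-e_3$.*
2. *If $\kappa-\kappa_c>0$ is small enough, there is a triangular skyrmion crystal $m_*$ such that*
$$\bar E_\kappa(m)\ge \bar E_\kappa(m_*)\qquad\text{for every periodic map } m,$$
*with equality only if $m$ is a rigid motion of $m_*$. Moreover, $\liminf_{L\to\infty}L^{-2}\int_{[-L/2,L/2]^2}e_\kappa(m)\ge\bar E_\kappa(m_*)$ for every $m\in H^1_{\rm loc}$. With $\lambda=-\log(\kappa-\kappa_c)$,*
$$\ell=\lambda+\tfrac12\log\lambda+O(1),\qquad -\bar E_\kappa(m_*)\asymp(\kappa-\kappa_c)/\lambda^2 .$$

Call $\kappa$ *admissible* if $0<\kappa\le 9/4$ in (Z), or $0<\kappa<4/\pi$ in (A). In (A) this is the whole range in which the isolated skyrmion exists as a minimizer [3].

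**Theorem 2.** *For every admissible $\kappa$ there is $\rho_0>0$ such that the following holds for $0<\rho<\rho_0$.*

1. *Among periodic maps with $\bar N=\rho$, the energy $\bar E_\kappa$ has a unique minimizer $m_\rho$ up to rigid motions. It is a triangular skyrmion crystal.*
2. *Let $\Omega$ be a bounded Lipschitz domain and let $d_L/|L\Omega|\to\rho$ as $L\to\infty$. Then $|L\Omega|^{-1}\inf_{\mathcal A_{d_L}(L\Omega)}E_\kappa\to\bar E_\kappa(m_\rho)$. If $m_L$ attains the infimum up to $o(L^2)$, then $\frac1{4\pi}J(m_L)(L\,\cdot)\rightharpoonup\rho$ as measures in $\Omega$.*

Thus skyrmions fill the domain uniformly. The next theorem answers the other two questions of [14] in the regime where they were posed. Let $r_d$ be the largest radius for which $\Omega$ contains $d$ disjoint open discs of that radius.

**Theorem 3.** *Let $\Omega$ be bounded and simply connected with $C^{1,\alpha}$ boundary. Fix $\kappa>0$ and $d\ge1$. Let $Q_n\to\infty$, and let $m_n$ minimize*
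$$\int_\Omega|\nabla m|^2-2\kappa\, m'\cdot\nabla m_3+(Q_n-1)|m'|^2$$
*over $\mathcal A_d(\Omega)$. Along a subsequence, the energy densities converge as measures to $8\pi\sum_{j=1}^d\delta_{x_j}$, where the discs $B(x_j,r_d)$ are disjoint and contained in $\Omega$.*

Such minimizers exist for large $n$ if $|\Omega|\ge \overline Cd/\kappa^2$, with $\overline C$ universal [14, Theorem 2.5].

Section 2 recalls the calibration of [3, 4, 10] and proves that it extends past $\kappa_c$. Section 3 shows that minimizers consist everywhere of separated skyrmions, uniformly in their number. Section 4 reduces the energy exactly to a function of their positions. Section 5 minimizes this function, including all many-body terms. The idea there of charging long-range errors to local distortions and defects comes from [17]. Sections 6 and 7 complete the proofs.

## 2. The isolated skyrmion

Write $m=-(n\sin\theta,\cos\theta)$ with $n\in\mathbb S^1$ and $\theta\in[0,\pi]$. Regard $V$ and $W=\sqrt V$ as functions of $\theta$. The radial map $m_0(y)$ with $n=y/|y|$ and $\theta=\theta_0(|y|)$ is a critical point if
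$$\theta_0''+\frac{\theta_0'}r-\frac{\sin\theta_0\cos\theta_0}{r^2}+\frac{\kappa\sin^2\theta_0}r=\tfrac12V_\theta(\theta_0).\tag{2.1}$$

We use the following result ([10, Proposition 4.1] for (Z), [3, Theorem 1.1] for (A)). *For admissible $\kappa$, equation (2.1) has a solution with $\theta_0(0)=\pi$, $\theta_0(\infty)=0$ and $\theta_0'<0$ on $[0,\infty)$, for which $m_0$ is smooth.* So $m_0$ is a diffeomorphism onto $\mathbb S^2\setminus\{-e_3\}$, with $J(m_0)>0$.

For large $r$, (2.1) is the modified Bessel equation up to $O(\theta_0^2)$. Comparison gives $ce^{-1.1r}\le\theta_0\le Ce^{-0.9r}$. Variation of constants then gives, together with all derivatives,
$$\theta_0=a_\infty K_1(r)+O(e^{-1.8r}),\qquad a_\infty>0.\tag{2.2}$$
Put $a=-\theta_0'$, $b=\sin\theta_0/r$, $I=r^2(a^2-b^2)$ and $G=I-r^2V$. Then
$$I'=ra(2\kappa\sin^2\theta_0-rV_\theta),\qquad G'=2r(\kappa a\sin^2\theta_0-V),\tag{2.3}$$
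and as $r\to\infty$,
$$a=\theta_0\Big(1+\frac1{2r}+O(r^{-2})\Big),\qquad G\sim r\theta_0^2.\tag{2.4}$$

**Lemma 4.** *In model (Z) with $\kappa\le9/4$, we have $a(0)>1$.*

*Proof.* Suppose $a(0)\le1$. Use the increasing variable $t=\cos^2(\theta_0/2)$. By (2.3),
$$\frac{dI}{dt}=4r(\kappa\sin\theta_0-r)\le4\kappa^2t(1-t),\qquad\text{so}\qquad I\le\tfrac{81}{16}\big(2t^2-\tfrac43t^3\big).$$
Also $\frac{d}{dt}\log r=1/(2t\sqrt D)$, where
$$D=(1-t)\Big(1-t+\frac I{4t}\Big)\le1+\frac{17t-103t^2+54t^3}{32}.$$
Since $D^{-1/2}\ge1-\frac12(D-1)$, and $r/(2\sqrt t)\to1/a(0)\ge1$ as $t\to0$,
$$\log\frac r{2\sqrt t}\ge-\frac{34t-103t^2+36t^3}{256}\ge-\frac{34t-67t^2}{256}>-0.017 .$$
Hence $r\ge1.96\cos(\theta_0/2)$, that is, $b\le W/1.96$.

Set $k(\theta)=\int_0^\theta\big(\frac92\sin^2s-1.7\,W(s)\big)ds$ and $\Psi=G+rk(\theta_0)$. Where $\theta_0=\pi/2$ we have $r>1.385$ and $k=\frac{9\pi}8-1.7(4-2\sqrt2)<1.543$. At that point
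$$\Psi\le\tfrac{27}{16}-2r^2+1.543\,r<0.$$
By (2.3), $\Psi'\le1.7\,raW-(2rV-k)$. At any zero of $\Psi$,
$$2rV-k=r(a^2+V-b^2)\ge2ra\sqrt{V-b^2}\ge1.72\,raW,$$
so $\Psi'<0$ there. Thus $\Psi$ stays negative. But (2.4) gives $\Psi\sim0.15\,r\theta_0^2>0$ at infinity, a contradiction. ∎

Define functions on the sphere by
$$w(m_0(y))=\frac{a^2+b^2-V}{2ab},\qquad \Xi(m_0(y))=-G\frac y{|y|^2},\qquad \mathsf A(m_0(y))=\nabla m_0(y).$$
By (2.4) they extend continuously to $-e_3$, with values $\frac12$, $0$, $0$. The next lemma is the calibration of [3, 4, 10]. We include its short proof.

**Lemma 5.** *Let $\kappa$ be admissible. Then $|a-b|<W<a+b$ for $r>0$, so $|w|<1$ on $\mathbb S^2\setminus\{e_3\}$. The excess density*
$$q:=e_\kappa(m)-2w(m)J(m)-\operatorname{div}\Xi(m)$$
*is a continuous function of $(m,\nabla m)$, and*
$$(1-|w(m)|)\,|\nabla m-\mathsf A(m)|^2\le q\le2|\nabla m-\mathsf A(m)|^2.\tag{2.5}$$
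*On a torus or on the plane, with $\mathcal X(m)=\int q$ and $E_{\rm sk}=E_\kappa(m_0)$,*
$$E_\kappa(m)=E_{\rm sk}N(m)+\mathcal X(m),\qquad |E_{\rm sk}|<8\pi.\tag{2.6}$$

*Proof.* By (2.1), the functions $P_0=a+b-W$ and $P_\pm=W\pm(a-b)$ satisfy
$$P_i'=k_iP_i+b\,h_i(\theta_0),\tag{2.7}$$
where
$$k_0=W_\theta-\frac{1+\cos\theta_0}r,\qquad h_0=\kappa\sin\theta-W_\theta-W\cot\frac\theta2,$$
$$k_\pm=\mp W_\theta-\frac{1-\cos\theta_0}r,\qquad h_\pm=\pm\kappa\sin\theta-W_\theta+W\tan\frac\theta2 .$$
In both models $h_i/\sin\theta$ is strictly increasing in $\theta$. Hence $P_i\exp(-\int_1^rk_i)$ first increases (possibly on an empty interval) and then decreases. Its limit at $r=0$ is zero for $i=\pm$. It is positive for $i=0$, by Lemma 4 in (Z) and because $W(\pi)=0$ in (A). By (2.4) the function is positive for large $r$. So $P_i>0$ everywhere.

Write $\Xi=g(\theta)n$. By (2.3),
$$g=2\sin\theta\,(b-wa),\qquad g_\theta=2\kappa\sin^2\theta-2(a-wb).$$
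Thus $\Xi\in C^1(\mathbb S^2)$, with $|\Xi|\le C\theta^2$ and $|D\Xi|\le C\theta$. Away from the poles let $n=(\cos\phi,\sin\phi)$ and
$$\alpha=-\partial_n\theta,\quad\beta=\sin\theta\,\partial_{n^\perp}\phi,\quad\gamma=\partial_{n^\perp}\theta,\quad\delta=\sin\theta\,\partial_n\phi .$$
Then $J=\alpha\beta+\gamma\delta$, $\operatorname{div}\Xi=-g_\theta\alpha+g\beta/\sin\theta$, and $e_\kappa=\alpha^2+\beta^2+\gamma^2+\delta^2-2\kappa\alpha\sin^2\theta+V$. Therefore
$$q=(\alpha-a)^2+(\beta-b)^2+\gamma^2+\delta^2-2w\big[(\alpha-a)(\beta-b)+\gamma\delta\big].$$
This gives (2.5), at the poles by continuity. Finally, $\int\operatorname{div}\Xi(m)=0$, and $\int w(m)J(m)=N(m)\int_{\mathbb S^2}w$ by the degree formula and density of smooth maps. So (2.6) holds, with $E_{\rm sk}=2\int_{\mathbb S^2}w$. ∎

For any map $m$ define
$$Y=m_0^{-1}\circ m,\qquad \xi(y)=y-Y(y),$$
with $|Y|=\infty$ where $m=-e_3$. Thus $\xi(y)$ is the centre of the skyrmion that takes the value $m(y)$ at $y$. We have $\nabla m-\mathsf A(m)=-\mathsf A(m)\nabla\xi$, and $\mathsf A$ has singular values $a$ and $b$.

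**Lemma 6.** *Let $\kappa$ be admissible.*

(a) *If $q=0$ a.e. in $\mathbb R^2$, then $m$ is a translate of $m_0$, or $m\equiv-e_3$, or, in model (A) only, $m\equiv e_3$.*

(b) *The kernel of the Hessian of $E_\kappa$ at $m_0$, on tangent $H^1$ fields, is spanned by $\partial_1m_0$ and $\partial_2m_0$.*

*Proof.* (a) By (2.5), $m$ is Lipschitz. On any component of $\{m\ne\pm e_3\}$, $\xi$ is a constant $x$, so $m=m_0(\cdot-x)$ there. The only possible boundary point of the component is then $x$, so $m=m_0(\cdot-x)$ everywhere. If there is no component, $m$ is constant and $q=V(m)$.

(b) Apply (2.5) and (2.6) to $m_0(y+t\psi(y))$ with $\psi\in C_c^\infty$, and let $t\to0$. The Hessian in the direction $(\nabla m_0)\psi$ is at least $\int(1-|w|)|\nabla m_0\nabla\psi|^2$. By density and Fatou's lemma this holds for all tangent $H^1$ fields. Hence $\psi$ is constant for elements of the kernel. ∎

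**Proof of Theorem 1(1).** By (2.6), $E_{\rm sk}(\kappa)$ is the minimal degree-one energy. So it is concave on $(0,9/4]$. It is positive for $\kappa<1$, since $|m'|\le W$. The radial map defined by $r=\frac95\cos(\theta/2)\sin^{-1/4}(\theta/2)$ has
$$\frac{E_\kappa}{2\pi}=\frac{16}3\log2+\frac54-\frac{512}{209}\cdot\frac95\,\kappa+\frac{32}{21}\Big(\frac95\Big)^2,$$
as one finds by integrating in the variable $\sin^2(\theta/2)$. At $\kappa=9/4$ this is less than $-0.03$. So $E_{\rm sk}$ has exactly one zero $\kappa_c\in(0,9/4)$.

Now $E_{\kappa_c}=\mathcal X$, and for $\kappa\le\kappa_c$ the energy $E_\kappa$ is a convex combination of $E_0$ and $E_{\kappa_c}$. Lemma 6(a) gives the equality case. ∎

## 3. Minimizers consist of separated skyrmions

In Sections 3–5 we fix an admissible $\kappa_0$, and $m_0,q,\mathcal X$ refer to it. For small $\eta>0$ we study $F=\mathcal X-\eta\,\mathcal G$ in two cases.

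* **Case I.** $\mathcal G=N$. Then $F=E_\kappa-(E_{\rm sk}+\eta)N$ with $\kappa=\kappa_0$.
* **Case II.** The model is (Z), $\kappa_0=\kappa_c$, and $\mathcal G=\mathcal D/\mathcal D(m_0)$, where $\mathcal D(m)=2\int m'\cdot\nabla m_3$. Here $\mathcal D(m_0)>0$, and $F=E_\kappa$ with $\kappa=\kappa_c+\eta/\mathcal D(m_0)$.

In both cases $F(m_0)=-\eta$. From now on $\lambda=\log(1/\eta)$.

**Theorem 7.** *For small $\eta$, the functional $\bar F$ has a unique minimizer among periodic maps, up to rigid motions. It is a triangular skyrmion crystal with $\ell=\lambda+\frac12\log\lambda+O(1)$. The minimum is $-p$, where $p\asymp\eta/\lambda^2$.*

Passing to a sublattice does not change $\bar F$. So it suffices to consider tori whose nonzero periods all have length at least $1/\eta$. A *minimizer* will mean a minimizer of $F$ on such a torus, over all degrees. All constants and $o(1)$ terms are uniform in the torus and the minimizer.

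We use the projection argument of Hardt, Kinderlehrer and Lin [8]:

**(P)** *If $v\in H^1$ and $|v|\le1$, there is an $\mathbb S^2$-valued $\tilde m\in H^1$ that equals $v$ where $|v|=1$, has the same trace if that trace is $\mathbb S^2$-valued, and satisfies*
$$|\tilde m+e_3|\le C|v+e_3|,\qquad \int_{\{|v|<1\}}|\nabla\tilde m|^2\le C\int_{\{|v|<1\}}|\nabla v|^2 .$$

To see this, project $v$ to the sphere along rays from a point $z$ with $|z|<1/2$. The projection has derivative at most $C/|v-z|$, whose square is integrable in $z\in\mathbb R^3$. Now average over $z$.

**Lemma 8.** *Minimizers exist and satisfy $\|m\|_{C^k}\le C_k$ for all $k$.*

*Proof.* The functional $F$ has density $e_\kappa-\mu J/4\pi$, with $|\mu|\le8\pi-c$. This density is convex in $\nabla m$ and lies between $c|\nabla m|^2-C$ and $C|\nabla m|^2+C$. The direct method gives existence.

Let $D(r)=\int_{B(y,r)}|\nabla m|^2$ for $r\le2$. The harmonic extension of $m|_{\partial B(y,r)}$ has Dirichlet energy at most $C\min(rD',\sqrt{rD'})$; the second bound uses $|m|=1$ and interpolation. By (P) and minimality,
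$$D\le C\min\big(rD',\sqrt{rD'}\big)+Cr^2 .$$
If $D(1)$ is large, this gives $D'\ge cD^2$ on $[1,2]$. Hence $D(1)\le C$. The linear bound then gives $D(r)\le Cr^c$, so $m$ is uniformly Hölder continuous.

The Euler–Lagrange equation is that of $E_\kappa$. It has the form $\Delta m=f(m,\nabla m)$, with $f$ smooth and of quadratic growth. The standard estimates for Hölder continuous solutions [7, Ch. VI] finish the proof. ∎

The next lemma excludes domain walls and every other structure of positive excess, even at a single place in an arbitrarily large torus.

**Lemma 9.** *Given $\sigma>0$, if $\eta$ is small enough then every minimizer has $q<\sigma$ everywhere.*

*Proof.* We may assume that $\sigma$ is small. Suppose $\{q\ge\sigma\}$ is nonempty. Let $\mathfrak d$ be the distance to this set, and let $n$ be the size of a maximal 2-separated subset of it in $T$. Put $\mathcal X_r=\int_{\{\mathfrak d<r\}}q$. By Lemma 8, for $r\ge1$,
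$$|\{\mathfrak d<r\}|\le Cnr^2,\qquad c_\sigma n\le\mathcal X_r\le Cnr^2.\tag{3.1}$$
We show that $\mathcal X_r$ must grow faster than $r^2$.

*Step 1: consequences of compactness.* Call $y$ *reversed* if $m$ is within a small fixed distance of $e_3$ in $C^1(B(y,10))$. Call $y$ *normal* if the same holds with $-e_3$ or a translate of $m_0$ in place of $e_3$. By Lemmas 8 and 6(a), every point with $\mathfrak d>C$ is normal or, in model (A) only, reversed. Nearby points cannot have different types. So for large $r$, each component of $\{\mathfrak d>r/4\}$ has a single type. Let $\Omega_r$ be the normal part of $\{r/2<\mathfrak d<3r\}$.

Given $\tau>0$, choose $L_\tau$ so that the mean of $\theta_0(|\cdot|)$ over every disc of radius $L_\tau$ is at most $\tau/2$. Then there is $C_\tau$ such that, for all normal $y$,
$$\frac1{\pi L_\tau^2}\int_{B(y,L_\tau)}\theta\le\tau+C_\tau\int_{B(y,C_\tau)}q .$$
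Otherwise a limit of translated minimizers would contradict Lemma 6(a). Integrating in $y$ and enlarging $C_\tau$, we get for large $r$
$$\int_{\Omega_r}\theta\le C\tau nr^2+C_\tau\mathcal X_{4r}.\tag{3.2}$$

*Step 2: a regularized centre field.* We have $a\asymp\theta_0$ and $b\asymp\theta_0/(1+|Y|)$ at radius $|Y|$. Hence
$$\theta\,\big|\nabla|Y|\big|\le C|\nabla m|,\qquad\theta|\nabla Y|\le C(1+|Y|)|\nabla m|.$$
On $\{|Y|\ge1/2\}$ we have $|w|\le1-c$, so (2.5) gives
$$|\nabla m|^2\le C(q+\theta^2),\qquad\theta^2|\nabla\xi|^2\le C(1+|Y|)^2q.\tag{3.3}$$
The first of these bounds holds everywhere, by Lemma 8.

Put $L=r^{1/4}$ and $\omega=(1+\min(|Y|,L))^2$. Fix once and for all a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. On the normal components set
$$\tilde\xi=y-\chi(|Y|-L-1)\,Y,$$
with the following modification in the cores. Each normal point with $|Y|<1/2$ lies within distance 1 of a point $x$ with $m(x)=e_3$. The discs $B(x,3)$ are disjoint, and $1/2\le|Y|\le3$ on $B(x,2)\setminus B(x,1)$. In $B(x,1)$ replace $\xi$ by its mean over that annulus, and interpolate with a cutoff in the annulus.

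Then $\tilde\xi-y$ is periodic, Lipschitz and bounded by $CL$. Moreover,
$$\int_{\Omega_r}\frac{\theta^2}\omega|\nabla\tilde\xi|^2\le C\mathcal X_{4r}+Cnr^2e^{-L}.\tag{3.4}$$
On $\{|Y|\le L\}$ this follows from (3.3), with Poincaré's inequality on the annuli. On $\{|Y|>L\}$ the integrand is at most $C(|\nabla m|^2+\theta^2)\le C(q+e^{-L})$.

*Step 3: the competitor.* We erase the skyrmions whose centres are near the bad set. Let $K\ge1$ and $t\in[r,2r]$. On the normal components of $\{\mathfrak d>r/4\}$ put
$$\zeta_t=\min\Big\{1,\ \frac{r\,(\mathfrak d(\tilde\xi)-t)_+}{K\omega}\Big\},$$
and put $\zeta_t=0$ elsewhere. For large $r$ this function is periodic and Lipschitz. It vanishes on $\{\mathfrak d\le r/2\}$ and equals 1 at normal points with $\mathfrak d\ge3r$. Let $\tilde m$ be obtained by (P) from $v=-e_3+\zeta_t(m+e_3)$.

On $\Sigma_t=\{0<\zeta_t<1\}\subset\Omega_r$, using $\theta|\nabla\omega|\le C\omega|\nabla m|$, we have
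$$|\nabla v|^2+|v+e_3|^2\le C\Big(q+\theta^2+\frac{r^2\theta^2}{K^2\omega^2}|\nabla\tilde\xi|^2\Big).$$
A given point lies in $\Sigma_t$ for a fraction at most $K\omega/r^2$ of the values of $t$. Also $\omega\theta^2\le C\theta$ and $\omega\le r$. Averaging in $t$ and using (3.2) and (3.4), we find $t$ with
$$\mathcal C:=\int_{\Sigma_t}\big(|\nabla v|^2+|v+e_3|^2\big)\le C\big(K\tau+r^2e^{-L}\big)n+C\Big(\frac1K+\frac{KC_\tau}r\Big)\mathcal X_{4r}.$$

By (2.5) and (P), $\mathcal X(\tilde m)\le\mathcal X(m)-\mathcal X_{r/2}+C\mathcal C$. We also have
$$|\mathcal G(\tilde m)-\mathcal G(m)|\le Cnr^2+C\mathcal C.$$
Indeed, outside $\{\mathfrak d<3r\}$ the two maps differ only at reversed points. These occur only in Case I. They contribute nothing if the degree is computed with an area form that vanishes near $e_3$. Minimality now gives
$$\mathcal X_{r/2}\le C\big(\eta r^2+K\tau+r^2e^{-L}\big)n+C\Big(\frac1K+\frac{KC_\tau}r\Big)\mathcal X_{4r}.$$

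*Step 4: iteration.* Choose $K$ large, then $\tau$ small, then $r_0$ large. Since $\mathcal X_{r/2}\ge c_\sigma n$, we obtain
$$\mathcal X_{4r}\ge100\,\mathcal X_{r/2}\qquad\text{whenever } r\ge r_0\text{ and }\eta r^2\le c'_\sigma .$$
For any fixed $j$ and small $\eta$ we can iterate $j$ times. By (3.1) this gives $100^jc_\sigma\le C\,64^jr_0^2$, which is false for large $j$. ∎

## 4. Exact reduction to the positions

Let $R$ be large and $0<\eta\le e^{-R}$. Let $X\subset\mathbb R^2$ be any $1.8R$-separated set, finite or infinite. In the chart $u=\theta n\in\mathbb R^2$, define the map $M_X$ by
$$u(y)=\sum_{x\in X}\chi(|y-x|-R)\,\theta_0(|y-x|)\frac{y-x}{|y-x|}.$$
It equals $m_0(\cdot-x)$ on $B(x,0.8R)$. Since $1.8>\sqrt3$, at most two terms are nonzero at any point.

Let $\Theta_{x,j}=\chi(|\cdot-x|-2)\,\partial_jm_0(\cdot-x)$, and consider the conditions
$$\int(m-M_X)\cdot\Theta_{x,j}=0\qquad(x\in X,\ j=1,2).\tag{4.1}$$
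They do not depend on $R$. Put
$$U(s)=4\pi a_\infty^2K_0(s),\qquad U_R(s)=\chi(s-2R)\,U(s).$$
This repulsive interaction is known from formal asymptotics; see for example [6].

**Proposition 10.** *There are a map $v_X:\mathbb R^2\to\mathbb S^2$ and a function $g(X,\cdot)$, both covariant under rigid motions of $X$, with the following properties. The constants do not depend on $X,R,\eta$.*

(a) *$\|v_X-M_X\|_{C^{2,1/2}}\le Ce^{-R}$. Every solution of the Euler–Lagrange equation that satisfies (4.1) and $\|m-M_X\|_{C^{2,1/2}}\le c$ equals $v_X$.*

(b) *If $X$ is $\Gamma$-periodic, then $N(v_X)=\#(X/\Gamma)$ and*
$$F(v_X)=\sum_{x\in X/\Gamma}\Big(-\eta+\frac12\sum_{x'\in X\setminus\{x\}}U_R(|x-x'|)\Big)+\int_Tg(X,y)\,dy.$$

(c) *$|g|\le CR^2e^{-2R}$. If $X$ and $X'$ agree in $B(y,r)$, then $|g(X,y)-g(X',y)|\le CR^2e^{-2R}e^{-cr/R}$.*

(d) *$g(X,y)$ is smooth under displacements in $\ell^\infty(X;\mathbb R^2)$ that preserve the separation condition. Its $k$-th derivative has norm at most $C_kR^2$.*

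*Proof.* This is a Lyapunov–Schmidt reduction in uniform Hölder spaces.

*Step 1: the equation.* Let $\Pi_m$ be the projection onto $m^\perp$. The first variation of $F$ is $2\int\mathcal T(m)\cdot\dot m$, where
$$\mathcal T(m)=\Pi_m\big[-\Delta m+\kappa(-\nabla m_3,\operatorname{div}m')+\tfrac12\nabla V(m)\big].$$
For $\mathbb R^3$-valued $v$ near $M_X$, with $\hat v=v/|v|$, and for $\nu\in\ell^\infty(X;\mathbb R^2)$, set
$$\Phi_X(v,\nu)=\Big(\mathcal T(\hat v)+\hat v\,(1-\Delta)(|v|-1)-\Pi_{\hat v}\sum\nu_{x,j}\Theta_{x,j},\ \ \Big(\int(v-M_X)\cdot\Theta_{x,j}\Big)_{x,j}\Big).$$
This maps $C^{2,1/2}\times\ell^\infty$ to $C^{0,1/2}\times\ell^\infty$. It is smooth on a fixed neighbourhood of $(M_X,0)$, jointly with displacements of $X$, and each derivative is uniformly bounded. At a zero of $\Phi_X$, the component along $\hat v$ forces $|v|=1$.

We have $\|\Phi_X(M_X,0)\|\le Ce^{-R}$. The cutoff contributes $O(e^{-R})$, the difference $\kappa-\kappa_0$ contributes $O(\eta)$, and two overlapping tails contribute $O(e^{-|y-x|-|y-x'|})$.

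*Step 2: uniform invertibility.* Let $\mathcal L_X=D\Phi_X(M_X,0)$. Its principal part is $-\Delta$. At the constant map $-e_3$ the corresponding operator is $\mathcal L_\infty=1-\Delta$, which is invertible.

Let $\mathcal L_x$ be the corresponding operator at the exact skyrmion $m_0(\cdot-x)$, with $\kappa=\kappa_0$. It is a compact perturbation of $(1-\Delta)\oplus\mathrm{id}$, so it has index zero. Suppose $\mathcal L_x(\varphi,\nu)=0$. Then $\varphi$ decays exponentially. Its normal component is annihilated by $1-\Delta$, and so vanishes. Testing with $\partial_jm_0(\cdot-x)$ gives $\nu=0$. Lemma 6(b) and the constraints then give $\varphi=0$. So $\mathcal L_x$ is invertible.

Choose cutoffs with $\chi_\infty^2+\sum_x\chi_x^2=1$, with derivatives $O(1/R)$, such that $\chi_x=1$ on $B(x,R/4)$ and $\chi_x=0$ outside $B(x,R/2)$. A cutoff acts on a sequence through its values at the points of $X$. On the support of $\chi_i$, the operators $\mathcal L_X$ and $\mathcal L_i$ differ by $O(e^{-R/4})$. Commutators with $\chi_i$ are $O(1/R)$, and the supports have bounded overlap. Hence $\sum_i\chi_i\mathcal L_i^{-1}\chi_i$ is a left and right inverse of $\mathcal L_X$ up to $O(1/R)$. Therefore $\|\mathcal L_X^{-1}\|\le C$.

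The implicit function theorem gives a unique zero $(v_X,\nu_X)$ in a fixed ball about $(M_X,0)$. It lies at distance $O(e^{-R})$ from the centre, and its derivatives under displacements of $X$ are uniformly bounded. Uniqueness gives covariance and (a).

*Step 3: locality.* Let $X$ and $X'$ agree in $B(y,r)$, and put $z=(v_X-v_{X'},\nu_X-\nu_{X'})$. In $B(y,r-2R)$, $z$ solves a homogeneous linear system whose coefficients are within $O(e^{-R})$ of those of $\mathcal L_X$. Multiply $z$ by a cutoff of width $R$ and apply $\mathcal L_X^{-1}$. This gives
$$\|z\|_{B(y,s)}\le \frac CR\,\|z\|_{B(y,s+2R)}\qquad(1\le s\le r-4R).$$
By iteration, $\|z\|_{B(y,1)}\le Ce^{-R}e^{-cr/R}$.

Let $m_t$ be the normalization of $M_X+t(v_X-M_X)$, and put
$$g_1(X,\cdot)=2\int_0^1\mathcal T(m_t)\cdot\partial_tm_t\,dt.$$
For periodic $X$ we have $F(v_X)-F(M_X)=\int_Tg_1$. Both factors in $g_1$ are $O(e^{-R})$, and both obey the locality bound just proved. So $g_1$ satisfies (c) and (d).

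*Step 4: the energy of $M_X$.* There are no triple overlaps, so $F(M_X)$ is exactly a sum of one-body and two-body terms. The one-body term is $F(M_{\{0\}})=-\eta+O(Re^{-2R})$.

The two-body term $F(M_{\{0,x\}})-2F(M_{\{0\}})$ vanishes for $|x|\ge2R$. Let $|x|<2R$. The degree is additive and does not contribute. In the overlap both distances are at least $0.8R$, so there $e_\kappa=|\nabla u|^2+|u|^2+O(e^{-2.4R})$. Put $k=-a_\infty\nabla K_0(|\cdot|)$ and $k_R=\chi(|\cdot|-R)k$. By (2.2), the two-body term is
$$2\int\big(\nabla k_R:\nabla k_R(\cdot-x)+k_R\cdot k_R(\cdot-x)\big)+O(R^2e^{-2R}).$$
We have $(1-\Delta)k_R=f-2\pi a_\infty\nabla\delta_0$, where $f=O(e^{-R})$ is supported in $\{R-1\le|y|\le R\}$. The integral above therefore equals
$$\int f\cdot k_R(\cdot-x)=\int f\cdot k(\cdot-x)+O(Re^{-2R}).$$
Since $(1-\Delta)k(\cdot-x)=0$ near the support of $k_R$,
$$\int f\cdot k(\cdot-x)=-2\pi a_\infty(\operatorname{div}k)(-x)=2\pi a_\infty^2K_0(|x|).$$
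Thus the two-body term is $U_R(|x|)+O(R^2e^{-2R})$. Its derivatives in $x$, and those of $U_R(|x|)$, are $O(R^2)$.

Assign to each $x$ its one-body error and half of its two-body errors. Spread this amount over $B(x,1)$ with a fixed smooth radial bump of mass one. Adding the result to $g_1$ defines $g$. ∎

## 5. Crystallization: proof of Theorem 7

### 5.1. The centres of a minimizer

Let $m$ be a minimizer. By Lemmas 8, 9 and 6(a), every local limit of minimizers as $\eta\to0$ is $\pm e_3$ or a translate of $m_0$. Since $T$ is connected, either every point is reversed or every point is normal. In the first case we are in Case I and $N(m)=0$, so $F(m)\ge0$. Assume the second case.

Because $m_0$ is a diffeomorphism, the points of $m^{-1}(e_3)$ have mutual distances tending to infinity. On discs of diverging radius about these points, $m$ is $o(1)$-close in $C^3$ to the corresponding translate of $m_0$. Elsewhere it is $o(1)$-close to $-e_3$.

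The matrix $\int\partial_im_0\cdot\Theta_{0,j}$ is positive definite. So we can move each point by $o(1)$, in a unique way, to achieve (4.1). Call the resulting periodic set $X$. Let $s$ be its minimal distance, with $s=\infty$ if $X$ is empty.

First take $R=\min(s,\lambda)/1.9$. Then $R\to\infty$ and $\|m-M_X\|_{C^3}=o(1)$, so $m=v_X$ by Proposition 10(a). Suppose $s\le\lambda$. Remove from $X$ the $\Gamma$-orbit of one point of a closest pair, obtaining $X'$. By minimality and Proposition 10(b),(c),
$$0\le F(v_{X'})-F(v_X)\le\eta-U(s)+CR^4e^{-2R}.$$
Since $s=1.9R$, this gives $U(s)\le2\eta$. In all cases, therefore,
$$s\ge(1-o(1))\lambda.\tag{5.1}$$

**From now on $R=\lambda/1.9$**, so that $e^{-2R}=\eta^{20/19}$. By (5.1), we have $m=v_X$ for this $R$ too.

### 5.2. Site energies and the optimal spacing

Let $\zeta_x(y)=\chi(|y-x|/R-3)$. Let $\beta$ be smooth, with $0\le t\beta(t)\le1$ for $t\ge0$ and $t\beta(t)=1$ for $t\ge1$. Define
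$$S(X,x)=\int\zeta_x\,\beta\Big(\sum_{x'\in X}\zeta_{x'}\Big)\,g(X,\cdot).$$
For $\ell\in[0.99\lambda,1.01\lambda]$ let $\mathcal O=\{y\in T:\operatorname{dist}(y,X)>\ell\}$. The weights sum to one outside $\mathcal O$, so
$$\int_Tg=\sum_{x\in X/\Gamma}S(X,x)+O(\eta^{1.05}|\mathcal O|).\tag{5.2}$$

Let $\Lambda^n$ be the hexagonal patch of points of $\Lambda_\ell$ within graph distance $n$ of $0$. For $u:\Lambda^n\to\mathbb R^2$ with $\|u\|_\infty\le2$, put
$$S_n(u)=S\big((\mathrm{id}+u)\Lambda^n,u(0)\big),\qquad H_1=S_1,\qquad H_n=S_n-S_{n-1}.$$
By Proposition 10(c),(d), we have $|H_n|\le CR^4\eta^{20/19}e^{-cn}$ and $\|D^kH_n\|\le C_kR^4$.

If $|f|\le\epsilon\le1$ and $|f^{(k)}|\le M$ on $[-1,1]$, then $|f'(0)|+|f''(0)|\le C_k(1+M)\epsilon^{1-2/k}$. Apply this along lines, with $k$ large. Since $20/19>1.05$, we obtain for $\|u\|_\infty\le1$
$$|H_n|+\|DH_n\|+\|D^2H_n\|\le\epsilon_n:=\eta^{1.05}e^{-cn}.\tag{5.3}$$
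In particular $S_*(\ell):=S(\Lambda_\ell,0)=\sum_nH_n(0)$ is $C^1$ in $\ell$, and $|S_*|+|S_*'|\le C\eta^{1.05}$.

The value of $F$ on one cell of $v_{\Lambda_\ell}$ is
$$f(\ell)=-\eta+3U(\ell)+S_*(\ell),$$
and the cell has area $A(\ell)=\frac{\sqrt3}2\ell^2$. We have $f(0.99\lambda)>0$, while $f(\lambda)$ and $f(1.01\lambda)$ both equal $-(1+o(1))\eta$. Hence $f/A$ attains its minimum in the interior of the interval.

Fix a minimum point $\ell$ and call the minimum $-p$. Then $p\asymp\eta/\lambda^2$, and
$$f(\ell)+pA(\ell)=0,\qquad f'(\ell)+pA'(\ell)=0.\tag{5.4}$$
The second equation gives
$$U(\ell)\asymp p\ell\asymp\eta/\lambda,\qquad\ell=\lambda+\tfrac12\log\lambda+O(1).\tag{5.5}$$

### 5.3. A cell inequality

Let $\mathrm{Vor}(x)$ be the Voronoi cell of $x$ intersected with $B(x,\ell)$. Then
$$|T|=\sum_{x\in X/\Gamma}|\mathrm{Vor}(x)|+|\mathcal O|.$$
Fix a small $\gamma>0$. Call $x$ *regular* if $B(x,3\ell/2)$ contains exactly six other points of $X$, and these lie within $\gamma\ell$ of the six vertices of a regular hexagon with centre $x$ and radius $\ell$. They are the *neighbours* of $x$.

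We use Fejes Tóth's theorem [5]: *every Voronoi cell of a 1-separated planar set has area at least $\sqrt3/2$, with equality only for the regular hexagon of inradius $1/2$.* The same holds for cells truncated at radius 1, as one sees by enlarging the set to a maximal 1-separated one. In the equality case there are six points at distance 1 and no others closer than $\sqrt3$. By compactness, (5.1) and (5.5), there is $\gamma'>0$ such that for small $\eta$
$$|\mathrm{Vor}(x)|\ge(1+\gamma')A(\ell)\qquad\text{if $x$ is not regular.}\tag{5.6}$$

For regular $x$, let $\ell+t_k$ be the distances to its neighbours, in cyclic order. Let $\alpha_k$ be the angles between consecutive neighbours. Define the *defect* $\delta(x)\ge0$ by
$$\delta(x)^2=\min\Big\{1,\ \sum_kt_k^2+\ell^2\sum_k(\alpha_k-\pi/3)^2\Big\},$$
and put $\delta(x)=1$ if $x$ is not regular. Put $\tau(x)=\sum_kt_k$ if $\delta(x)<1$, and $\tau(x)=0$ otherwise.

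**Lemma 11.** *For every $x\in X$,*
$$-\eta+\frac12\sum_{x'\ne x}U_R(|x-x'|)+p|\mathrm{Vor}(x)|+S_*(\ell)+\tfrac16S_*'(\ell)\tau(x)\ge cU(\ell)\,\delta(x)^2.$$

*Proof.* If $x$ is not regular, then by (5.4) and (5.6) the left side is at least $\gamma'pA(\ell)-3U(\ell)$. This exceeds $U(\ell)$ by (5.5).

Let $x$ be regular. Then $U_R=U$ at the six distances, and $\mathrm{Vor}(x)$ is the hexagon bounded by the six bisectors. With $h_k=(\ell+t_k)/2$,
$$|\mathrm{Vor}(x)|=\sum_k\Big(h_kh_{k+1}\tan\frac{\alpha_k}2-\frac12(h_k-h_{k+1})^2\cot\alpha_k\Big).$$
We have $\sum\alpha_k=2\pi$, and the tangent is strictly convex near $\pi/6$. Taylor's formula and Young's inequality give
$$|\mathrm{Vor}(x)|\ge A(\ell)+\tfrac16A'(\ell)\sum t_k+c\ell^2\sum(\alpha_k-\pi/3)^2-C\sum t_k^2 .$$
By (5.4), the left side in the lemma is therefore at least
$$\frac12\sum\big[U(\ell+t_k)-U(\ell)-U'(\ell)t_k\big]+cp\ell^2\sum(\alpha_k-\pi/3)^2-Cp\sum t_k^2+\tfrac16S_*'(\ell)\Big(\tau(x)-\sum t_k\Big).$$

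The function $U$ is convex, with $U''\ge cU(\ell)$ on $[\ell-1,\ell+1]$. So the first sum is at least $cU(\ell)\sum\min(t_k^2,|t_k|)$. Half of it absorbs the third term when $\gamma$ is small, because $p\le CU(\ell)/\ell$ and $|t_k|\le\gamma\ell$. Since $p\ell^2\ge U(\ell)\,c\ell$, the second term controls the angles only with weight $c\,U(\ell)\,\ell$. The last term occurs only when $\delta(x)=1$, and is $O(\eta^{1.05})\sum|t_k|$.

Using $p\asymp U(\ell)/\ell$, $\eta^{1.05}=o(p)$ and $\sum|t_k|\le6+\sum\min(t_k^2,|t_k|)$, we conclude that the left side is at least
$$c_1\,p\,\delta(x)^2,\tag{5.7}$$
with $c_1>0$ independent of $\eta$. The bound (5.7) also holds for non-regular $x$, since $U(\ell)\ge p$. This is the stated inequality with $c=c_1p/U(\ell)\asymp1/\ell$. ∎

Thus the constant in Lemma 11, unlike our other constants, depends on $\eta$. Below we use the lemma only in the uniform form (5.7).

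### 5.4. The many-body terms

The site energies $S$ are small, but smallness alone would give only approximate crystallization. We need their linear part to cancel after summation.

**Lemma 12.** *With sums over $X/\Gamma$,*
$$\Big|\sum_x\Big(S(X,x)-S_*(\ell)-\tfrac16S_*'(\ell)\tau(x)\Big)\Big|\le C\eta^{1.05}\sum_x\delta(x)^2.$$

*Proof.* Put $\Delta=\sum_x\delta(x)^2$ and
$$D_n(x)=\sum_{x'\in X\cap B(x,4n\ell)}\delta(x')^2.$$
Call $x$ *$n$-good* if $D_n(x)\le c_0n^{-4}$, where $c_0$ is a small constant. Otherwise call it *$n$-bad*. An $n$-good point is also $(n-1)$-good. By separation,
$$\sum_xD_n(x)\le Cn^2\Delta,\qquad\#\{n\text{-bad points}\}\le Cn^6\Delta.\tag{5.8}$$

A *flag* is a pair $\mathfrak f=(x,x')$ with $\delta(x)<1$ and $x'$ a neighbour of $x$. Put $t(\mathfrak f)=|x-x'|-\ell$. Then $|t(\mathfrak f)|<1$ and $\sum_{\mathfrak f}t(\mathfrak f)=\sum_x\tau(x)$.

*Charts.* Let $\mathfrak f=(x,x')$, with $x$ $n$-good. Let $\mathcal R$ be the rigid motion taking $0$ to $x$ and a fixed lattice direction to that of $x'-x$. In $B(x,3n\ell)$, each bond between neighbours lies in two triangles that are equilateral of side $\ell$ up to $O(\sqrt{D_n(x)})$.

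Follow a chain of $O(n)$ adjacent triangles starting at $\mathfrak f$. Each step changes the orientation, relative to the corresponding chain in $\mathcal R\Lambda_\ell$, by $O(\sqrt{D_n(x)}/\ell)$. Hence each point of $\mathcal R\Lambda^n$ is within $Cn^2\sqrt{D_n(x)}\le1$ of a point of $X$, which is unique by separation. We obtain a labelling
$$\phi_{\mathfrak f}=\mathcal R\circ(\mathrm{id}+u_{\mathfrak f}):\Lambda^n\to X,\qquad\|u_{\mathfrak f}\|_\infty\le Cn^2\sqrt{D_n(x)}\le1 .$$
It preserves adjacency and cyclic order, and the labellings for different $n$ are consistent. By separation its image contains $X\cap B(x,n\ell/2)$. Telescoping and Proposition 10(c) give, after decreasing $c$ in (5.3) if necessary,
$$S(X,x)=\sum_{n:\ x\text{ is }n\text{-good}}\ \frac16\sum_{\mathfrak f\text{ at }x}H_n(u_{\mathfrak f})+O\Big(\sum_{n:\ x\text{ is }n\text{-bad}}\epsilon_n\Big).\tag{5.9}$$

*Linearization.* Orient each bond $\mathfrak e=(z,z')$ of $\Lambda^n$, and let $\varepsilon_{\mathfrak e}(u)=(u(z')-u(z))\cdot(z'-z)/\ell$ be its linearized elongation. Chaining along triangles as before shows that every $u$ is within $Cn^2\max|\varepsilon_{\mathfrak e}(u)|$ of an infinitesimal rigid motion. The functional $DH_n(0)$ vanishes on such motions. By the Hahn–Banach theorem and (5.3),
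$$DH_n(0)u=\sum_{\mathfrak e}s_{n,\mathfrak e}\,\varepsilon_{\mathfrak e}(u),\qquad\sum_{\mathfrak e}|s_{n,\mathfrak e}|\le Cn^2\epsilon_n .$$
Taking $u(z)=z/\ell$ and summing over $n$ shows that $\sum_{n,\mathfrak e}s_{n,\mathfrak e}=S_*'(\ell)$. Also $\varepsilon_{\mathfrak e}(u_{\mathfrak f})=t(\phi_{\mathfrak f}\mathfrak e)+O(\|u_{\mathfrak f}\|_\infty^2)$. Taylor's formula gives
$$H_n(u_{\mathfrak f})=H_n(0)+\sum_{\mathfrak e}s_{n,\mathfrak e}\,t(\phi_{\mathfrak f}\mathfrak e)+O\big(n^6\epsilon_nD_n(x)\big).\tag{5.10}$$

*Cancellation.* Fix $n$ and $\mathfrak e$. The flag $\phi_{\mathfrak f}\mathfrak e$ is obtained from $\mathfrak f$ by a fixed sequence of reversals and turns to an adjacent neighbour. Each of these operations is injective and commutes with $\Gamma$. So $\mathfrak f\mapsto\phi_{\mathfrak f}\mathfrak e$ is an injection from the flags at $n$-good points into all flags, modulo $\Gamma$. By (5.8) it misses at most $Cn^6\Delta$ flags. Therefore
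$$\sum_{\mathfrak f\text{ at }n\text{-good points}}t(\phi_{\mathfrak f}\mathfrak e)=\sum_x\tau(x)+O(n^6\Delta).$$

Insert (5.10) into (5.9), sum over $x$, and use (5.8). The main terms are $\sum_x\big(S_*+\frac16S_*'\tau(x)\big)$. The error is at most $C\Delta\sum_nn^8\epsilon_n\le C\eta^{1.05}\Delta$. ∎

### 5.5. Conclusion

Combine Proposition 10(b), (5.2), (5.7) and Lemma 12. Since $\eta^{1.05}=o(p)$, every minimizer $m=v_X$ satisfies
$$F(m)+p|T|\ \ge\ \frac{c_1p}2\sum_{x\in X/\Gamma}\delta(x)^2+\frac p2\,|\mathcal O|.\tag{5.11}$$
A reversed minimizer has $F\ge0>-p|T|$. Hence $\bar F\ge-p$ for every periodic map.

The map $v_{\Lambda_\ell}$ attains this bound. So it is a minimizer, and hence a smooth critical point. By covariance and Proposition 10(b), it is a triangular skyrmion crystal.

Any periodic map attaining the bound is a minimizer on a sufficiently large torus. By (5.11), its set $X$ is nonempty and $\delta\equiv0$. Then every point is $n$-good for all $n$, with $u_{\mathfrak f}=0$. So $X$ is a rigid motion of $\Lambda_\ell$, and $m=v_X$ is the same rigid motion of $v_{\Lambda_\ell}$. This proves Theorem 7. ∎

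## 6. Proofs of Theorems 1 and 2

Write $F(m;\Sigma)$ for the integral over $\Sigma$ of the density used in Lemma 8. For any square $\Sigma$ of large side $L$ and any $m\in H^1(\Sigma;\mathbb S^2)$,
$$F(m;\Sigma)\ge-p|\Sigma|-CL^{3/2}.\tag{6.1}$$
Indeed, we may assume $F(m;\Sigma)\le0$, so that $\int_\Sigma|\nabla m|^2\le CL^2$. One of the outer $\lfloor\sqrt L\rfloor$ frames of unit width has Dirichlet energy at most $CL^{3/2}$. Cut $m$ off to $-e_3$ across that frame, using (P). Then extend periodically and apply Theorem 7.

**Theorem 1(2)** is Case II of Theorem 7, together with (6.1). ∎

**Proof of Theorem 2(1).** In Case I, let $\rho(\eta)=1/A(\ell)$ be the charge density of the crystal. It tends to zero with $\eta$.

It is also continuous. If $\eta_j\to\eta>0$, then by Lemma 8 a subsequence of the crystals, together with their spacings, converges to a periodic minimizer of $\bar F$ for the parameter $\eta$. By uniqueness its charge density is $\rho(\eta)$.

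So every small $\rho>0$ equals some $\rho(\eta)$. On maps with $\bar N=\rho$, the functionals $\bar E_\kappa$ and $\bar F$ differ by a constant, and Theorem 7 applies. ∎

**Proof of Theorem 2(2).** For the upper bound, cut $m_\rho$ off near $\partial(L\Omega)$ using (P), leaving a layer where the map equals $-e_3$. This changes the energy and the charge by $O(L)$. Correct the degree by inserting in that layer $o(L^2)$ small bubbles of degree $\pm1$, each of bounded energy.

For the lower bound, exhaust $\Omega$ by finitely many squares and apply (6.1) to their dilates. On the remainder use that the density is bounded below. This gives the limit of the energy.

It also shows that $F(m_L;L\Sigma)=-p|L\Sigma|+o(L^2)$ for every square $\Sigma\subset\Omega$. Let $\rho_\Sigma$ be a limit point of the mean of $J(m_L)/4\pi$ over $L\Sigma$. Applying (6.1) with a nearby parameter $\eta'$ gives
$$p(\eta')\ge p(\eta)+(\eta'-\eta)\rho_\Sigma .$$
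The function $p$ is a supremum of affine functions of $\eta$, and $\rho(\eta)$ is a continuous choice of subgradient. So $p$ is differentiable and $\rho_\Sigma=\rho$. The rescaled charges have bounded total variation, and the claim follows. ∎

## 7. Proof of Theorem 3

Put $\epsilon=(Q_n-1)^{-1/2}$ and rescale. Then $m=m_n$ minimizes model (A) on $\Omega/\epsilon$, with coupling $\tilde\kappa=\kappa\epsilon\to0$.

We use the following facts from [14, Proposition 2.2 and proof of Theorem 2.5]. The minimizer is smooth inside the domain and continuous up to the boundary. Its Dirichlet energy tends to $8\pi d$. The other two terms of the energy density tend to zero in $L^1$.

In this section $m_0,q,Y,\xi$ refer to $\tilde\kappa$, and constants do not depend on $\epsilon$.

*Step 1: uniform bounds on the profile.* The triangle inequalities of Lemma 5 read
$$|1-1/r|<-\big(\log\tan(\theta_0/2)\big)'<1+1/r.\tag{7.1}$$
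Integrating (2.3) gives
$$\mathcal P:=\int_0^\infty r\sin^2\theta_0\,dr=\tilde\kappa\int_0^\infty ra\sin^2\theta_0\,dr.$$
Since $a\le1+1/r$, we get $\mathcal P\le\tilde\kappa(2\mathcal P+1)$, so $\mathcal P\to0$.

Define $r_*$ by $\theta_0(r_*)=\pi/2$. By (7.1) and $\mathcal P\to0$, we have $r_*\to0$. Then (7.1) gives $\tan(\theta_0/2)\asymp r_*/r$ on $(0,1]$, and
$$c\,r_*e^{-r}/r\le\theta_0(r)\le C\,r_*\,re^{-r}\qquad(r\ge1).\tag{7.2}$$
Hence $c\tilde\kappa r_*\le\mathcal P\le Cr_*^2\log(1/r_*)$, and so $r_*\ge c\epsilon^2$.

For $r\ge1$ and small $\epsilon$, the coefficients in (2.7) satisfy $|k_i|\le3$ and $h_i\le-1/2$. Integrating backwards from $r+1$, where $P_i>0$, gives $P_i(r)\ge cb(r)$. We also have $a\le(1+r)b$ and
$$2a=P_0+P_+,\qquad1-w=\frac{P_+P_-}{2ab},\qquad1+w\ge\frac{P_0}{2b}.$$
So $a\ge cb$ and $1-|w|\ge c/r$. By (2.5) and (7.2),
$$q\ge\epsilon^Ce^{-2|Y|}\,|\nabla\xi|^2\qquad\text{on }\{1\le|Y|\le r_d/\epsilon\}.\tag{7.3}$$

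*Step 2: the centre field is almost constant.* Place truncated copies of $m_0$ in $d$ disjoint discs of radius $r_d/\epsilon$. By minimality, (2.6) and (7.2),
$$\mathcal X(m)\le\epsilon^{-C}e^{-2r_d/\epsilon}.$$
Fix $0<r'<r_d$ and let $\Sigma=\{1\le|Y|\le r'/\epsilon+5\}$. By (7.3) and $|\Sigma|\le C\epsilon^{-2}$,
$$\int_\Sigma\big(|\nabla\xi|+|\nabla\xi|^2\big)\to0.\tag{7.4}$$
By the coarea formula there are regular values $s\in[r'/\epsilon,r'/\epsilon+1]$ and $s'\in[10,11]$ of $|Y|$ such that $|\nabla\xi|$ has integral less than 1 over each of the two level sets.

*Step 3: counting level curves.* The set $\{|Y|=s\}$ is a finite union of Jordan curves. Orient them as the boundary of $\{|Y|<s\}$. The winding numbers of $Y$ along them add up to $d$.

On each curve $\gamma$, the field $\xi$ stays within distance 1 of a point $z_\gamma$. Thus $\gamma$ lies in the annulus $\big||y-z_\gamma|-s\big|\le1$. The winding number of $Y=y-\xi$ along $\gamma$ equals that of $\gamma$ about $z_\gamma$.

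Call $\gamma$ *large* if it encloses $z_\gamma$. Its winding number is then $\pm1$. Any other curve has winding number zero, and its interior lies in an annulus of width 2.

The large curves inside a given large curve $\gamma$ all enclose $B(z_\gamma,s-3)$. So they are nested, and no other level curve separates two of them. Their orientations therefore alternate. Consequently each outermost large curve, together with the curves inside it, contributes at most 1 to the total winding number.

Hence there are $d$ outermost large curves $\gamma_1,\dots,\gamma_d$, with centres $z_j$, each contributing exactly 1. Their interiors are disjoint, and they lie in $\Omega/\epsilon$ because $\Omega$ is simply connected. So the discs $B(z_j,s-1)$ are disjoint and contained in $\Omega/\epsilon$.

*Step 4: locating the energy.* The map $Y$ has degree one on the part of $\{|Y|<s\}$ inside $\gamma_j$. Repeat Step 3 there at the level $s'$. We find a large curve $\gamma_j'$, with centre $z_j'$, inside which $m$ covers $m_0(B(0,10))$. Since $\theta_0(10)\to0$, the Dirichlet energy inside $\gamma_j'$ is at least $8\pi-o(1)$.

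By (7.4) there is a horizontal line that meets $B(z_j',9)$, avoids $B(z_j,4)$, and on whose intersection with $\Sigma$ the integral of $|\nabla\xi|$ is less than 1. Follow its chord in $\bar B(z_j,s+1)$, starting from a point of $\gamma_j$. As long as we remain in $\Sigma$, we have $|\xi-z_j|\le2$, and hence $2\le|Y|\le s+3$. So the chord never leaves $\Sigma$. It crosses $\gamma_j'$, which gives $|z_j-z_j'|\le3$.

Thus each disc $B(z_j,16)$ carries Dirichlet energy at least $8\pi-o(1)$. These $d$ discs account for all the energy. Along a subsequence $\epsilon z_j\to x_j$, and the energy densities converge to $8\pi\sum_j\delta_{x_j}$. The discs $B(x_j,r')$ are disjoint and lie in $\Omega$.

The limit measure determines the points $x_j$. Repeating the argument along this subsequence with $r'\uparrow r_d$ completes the proof. ∎

**Scope.** The thresholds in Theorems 1 and 2 come from compactness arguments and are not explicit. We do not treat the whole lattice phase of model (Z), down to the transition to spirals.

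## References

1. A. N. Bogdanov, D. A. Yablonskii, Thermodynamically stable "vortices" in magnetically ordered crystals, *Sov. Phys. JETP* 68 (1989).
2. A. Bogdanov, A. Hubert, Thermodynamically stable magnetic vortex states in magnetic crystals, *J. Magn. Magn. Mater.* 138 (1994).
3. G. Di Fratta, C. B. Muratov, T. M. Simon, V. V. Slastikov, Uniqueness and radial symmetry of magnetic skyrmions, arXiv:2611.02141.
4. X. Duan, Symmetry and uniqueness of degree −1 minimizers of a chiral magnetic energy, arXiv:2610.39651.
5. L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum*, Springer, 1953.
6. D. Foster et al., Two-dimensional skyrmion bags in liquid crystals and ferromagnets, *Nature Phys.* 15 (2019).
7. M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton, 1983.
8. R. Hardt, D. Kinderlehrer, F.-H. Lin, Stable defects of minimizers of constrained variational principles, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 5 (1988).
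9. S. Ibrahim, T. Miura, C. Román, I. Shimizu, Phase transition thresholds and chiral magnetic fields of general degree, arXiv:2512.24598.
10. X. Li, Global minimality and local stability of chiral skyrmions, arXiv:2611.35580.
11. X. Li, C. Melcher, Lattice solutions in a Ginzburg–Landau model for a chiral magnet, arXiv:2002.12225.
12. C. Melcher, Chiral skyrmions in the plane, *Proc. R. Soc. A* 470 (2014).
13. S. Mühlbauer et al., Skyrmion lattice in a chiral magnet, *Science* 323 (2009).
14. C. B. Muratov, T. M. Simon, V. V. Slastikov, Existence of higher degree minimizers in the magnetic skyrmion problem, *Arch. Ration. Mech. Anal.* (2025), arXiv:2409.07205.
15. OpenAI, Universal optimality of the triangular lattice, preprint, 2026.
16. B. Schroers, M. Speight, T. Winyard, Towards a universal phase diagram of planar chiral magnets, arXiv:2512.19590.
17. F. Theil, A proof of crystallization in two dimensions, *Comm. Math. Phys.* 262 (2006).
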